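\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\mcl}{\mathcal}
\newcommand{\oo}{\infty}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Perron's method and the Wiener criterion for singular stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for the generalized parabolic Anderson equation on an arbitrary bounded open set, globally in time and in the full subcritical regime. Sub- and super-solutions are defined by testing with local-in-time solutions of the whole-space equation, and the upper and lower Perron solutions are shown to coincide for all continuous data. The solution is a locally Lipschitz function of the data and of the model, with a constant that does not depend on the domain. The usual renormalized approximations therefore converge uniformly, with no boundary counterterm. A lateral boundary point is regular if and only if it satisfies Wiener's criterion for the Laplacian.
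\end{abstract}

\section{Introduction}

The subject of this paper is the Dirichlet problem for singular stochastic partial differential equations on domains with no regularity. Given a bounded open set $\Omega\subset\RR^d$, a horizon $T>0$, bounded smooth functions $\sigma_1,\dots,\sigma_m$, and distributions $\xi_1,\dots,\xi_m$ on $\RR^d\times\RR$, we study
\begin{equation}\label{E:eq}
u_t=\Delta u+\sum_{i=1}^m\sigma_i(u)\,\xi_i\quad\text{in }Q:=\Omega\times(0,T],\qquad u=g\quad\text{on }\del_pQ,
\end{equation}
where $\del_pQ:=\overline Q\setminus Q$ and $g$ is continuous. For the heat equation, such problems are settled by potential theory. Perron's method assigns a solution to every $g$, and Wiener's criterion \cite{W} identifies the lateral points at which the prescribed values are taken.

We are interested in noises of parabolic regularity $\alpha-2$ for some $\alpha\in(0,1)$, such as spatial white noise in dimension two or three. The products in \eqref{E:eq} are then undefined and must be renormalized. In the absence of a boundary, this is done by the theory of regularity structures of Hairer \cite{H}, or by the paracontrolled calculus of Gubinelli, Imkeller, and Perkowski \cite{GIP}, and the works \cite{BHZ,CH,BCCH} cover the whole subcritical range $\alpha>0$. Global bounds on the torus were first proved, for $\alpha$ close to $1$, by Chandra, de Lima Feltes, and Weber \cite{CFW}. They were extended to all $\alpha>0$ by Esquivel and Schwarzfischer \cite{ES}, and to the generalized KPZ equation by Sauer and Steele \cite{SS}. Shen, Zhu, and Zhu \cite{SZZ} treat the whole plane for a restricted range of $\alpha$.

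Much less is known when there is a boundary. Gerencs\'er and Hairer \cite{GH1} developed a theory for flat boundaries, based on modelled distributions that blow up at a prescribed rate, and applied it to the generalized Anderson equation on a square and the KPZ equation on an interval. In \cite{GH2} they treated the linear Anderson equation and the $\Phi^4_3$ equation on a cube. For linear $\sigma$ and time-independent noise, the Dirichlet operator was constructed on boxes by Labb\'e \cite{L}, and for general classes of potentials and bounded domains by Matsuda and van Zuijlen \cite{MZ}. For nonlinear $\sigma$, we know of no result that covers the full subcritical range on a domain with boundary, and of none that covers rough boundaries. Our objective is to determine exactly on which domains \eqref{E:eq} can be solved.

The approach comes from the theory of pathwise viscosity solutions. Lions and Souganidis \cite{LS} define sub- and super-solutions by testing with local-in-time regular solutions of the rough part of an equation. Seeger \cite{S} showed that this small class of test functions suffices for Perron's method, provided that the local solution operator has a domain of dependence property. Here the test functions are the local-in-time solutions of the singular equation on all of $\RR^d$, for a given model $Z$ (see Section \ref{S:assumptions} and Definition \ref{D:sol}). The Perron envelopes are
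\begin{equation}\label{E:perron}
\begin{split}
\underline u&:=\sup\{w: w\text{ is a sub-solution and }w^*\le g\text{ on }\del_pQ\},\\
\overline u&:=\inf\{v: v\text{ is a super-solution and }v_*\ge g\text{ on }\del_pQ\}.
\end{split}
\end{equation}

\begin{theorem}\label{T:perron}
Assume \eqref{A:sigma} and \eqref{A:model}. Let $\Omega\subset\RR^d$ be bounded and open, and let $g\in C(\del_pQ)$.
\begin{enumerate}
\item[(a)] The envelopes \eqref{E:perron} coincide, and their common value $u^{Z,g}$ is a bounded continuous solution in $Q$.
\item[(b)] If $(\bar Z,\bar g)$ is a second such pair and $\|Z\|,\|\bar Z\|,\|g\|_\oo,\|\bar g\|_\oo\le M$, then
\[
\sup_Q|u^{Z,g}-u^{\bar Z,\bar g}|\le C\big(\|g-\bar g\|_\oo+\|Z;\bar Z\|\big).
\]
The constant depends on $M$, $T$, and the structure of the equation, but not on $\Omega$.
\item[(c)] If $Z$ and $g$ are smooth, then $u^{Z,g}$ is the variational solution of the renormalized equation.
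\end{enumerate}
\end{theorem}

Part (a) contains the comparison principle. The second result says that the noise has no influence on which boundary points are regular.

\begin{theorem}\label{T:wiener}
Under the same assumptions, $u^{Z,g}$ takes the values $g$ continuously on $\overline\Omega\times\{0\}$. If $x_0\in\del\Omega$ and $t_0\in(0,T]$, then
\[
\lim_{Q\ni(x,t)\to(x_0,t_0)}u^{Z,g}(x,t)=g(x_0,t_0)\quad\text{for all }g\in C(\del_pQ)
\]
if and only if
\begin{equation}\label{E:wiener}
\sum_{k\ge1}2^{k(d-2)}\operatorname{cap}\Big(\overline{B_{2^{-k}}(x_0)}\setminus\Omega,\;B_{2^{1-k}}(x_0)\Big)=\oo .
\end{equation}
\end{theorem}

Thus \eqref{E:eq} has a solution in $C(\overline Q)$ for every $g$ exactly when \eqref{E:wiener} holds on all of $\del\Omega$, and this solution is unique.

\begin{corollary}\label{C:noise}
Let $\xi$ be a spatially periodic noise for which the BPHZ models of its mollifications $\xi_\eps$ converge in probability, for instance spatial white noise with $d\in\{2,3\}$ or space-time white noise with $d=1$. Let $u_\eps$ solve \eqref{E:eq} with noise $\xi_\eps$ and with the counterterms of the periodic problem. Then $u_\eps$ converges in probability, uniformly on $Q$, at a rate that is independent of $\Omega$.
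\end{corollary}

For example, when $d=2$, this applies to
\[
u_t=\Delta u+\sigma(u)\xi_\eps-c_\eps\sigma'(u)\sigma(u)
\]
on every bounded open subset of the plane.

In \cite{S} the comparison principle is a hypothesis, whereas here it is the main difficulty. Near a rough boundary, $u$ need not have a H\"older modulus. Interior estimates give the nonlinearity the size $\operatorname{dist}(x,\del\Omega)^{\alpha-2}$, which need not be integrable against the Green function of $\Omega$. We never define the nonlinearity up to the boundary. Instead, on a time interval of length $\ell^2$, we approximate the solution by the heat flow in $\Omega$ plus the nonlinear part of the \emph{whole-space} solution operator. The error is a positive power of $\ell$ times a local average of the probability that Brownian motion is absorbed during that interval. Since a path is absorbed only once, these errors can be summed, whatever the domain. The dyadic summation is that of the sewing lemma of Gubinelli \cite{G}, in the semigroup form of Gubinelli and Tindel \cite{GT}. Once the estimate is proved, we identify the envelopes with the help of Wiener's device of exhausting $\Omega$ from within.

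The method is limited to scalar equations and Dirichlet conditions. We do not treat the gradient nonlinearities that are allowed on the square in \cite{GH1}.

\subsection*{Organization of the paper}
Section \ref{S:assumptions} lists the hypotheses and the results quoted from the theory of regularity structures. The whole-space solution operator is studied in Section \ref{S:prelim}, where sub- and super-solutions are defined. Section \ref{S:estimate} contains the main estimate, and the theorems are proved in Section \ref{S:perron}. Some classical facts about equations with smooth coefficients are collected in the Appendix.

\subsection*{Notation}
We write $u(t):=u(\cdot,t)$ and $P_t:=e^{t\Delta}$, and $p_t$ is the kernel of $P_t$. For an interval $I=[I^-,I^+]\subset[0,T]$, we set $\ell_I:=|I|^{1/2}$ and $P_I:=P_{|I|}$. The upper and lower semicontinuous envelopes on $\overline Q$ of a function $w$ on $Q$ are $w^*$ and $w_*$. The condenser capacity is denoted by $\operatorname{cap}$, and $C_b^\oo$ consists of the bounded functions with bounded derivatives of all orders.

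We fix $\kappa\in(0,\alpha)$ and $\nu:=(8d+16)/\kappa$, and define
\[
\rho_\ell(x):=\ell^{-d}\Big(1+\frac{|x|}{\ell}\Big)^{-\nu},\qquad
\mcl M_\ell\psi(x):=\sup_{y\in\RR^d}\Big(1+\frac{|x-y|}{\ell}\Big)^{-\nu}|\psi(y)| .
\]
Changing $\ell$ by a bounded factor changes these quantities by a bounded factor, and
\begin{equation}\label{E:weights}
p_{\ell^2}\le C\rho_\ell,\qquad \rho_\ell*\rho_{\ell'}\le C\rho_\ell\ \text{ for }\ell'\le\ell,\qquad \mcl M_\ell(\rho_\ell*|\psi|)\le\rho_\ell*|\psi| .
\end{equation}

\section{Assumptions}\label{S:assumptions}

The coefficients and the regularity exponent satisfy
\begin{equation}\label{A:sigma}
\sigma_1,\dots,\sigma_m\in C_b^\oo(\RR),\qquad \alpha\in(0,1)\setminus\mathbb Q .
\end{equation}
Irrationality only serves to avoid integer homogeneities, and is arranged by lowering $\alpha$ slightly.

We use the regularity structure of \cite{H,BHZ} for \eqref{E:eq}. It is generated by the polynomials $X^k$, symbols $\Xi_i$ of homogeneity $\alpha-2$, and an integration map $\mcl I$ that raises homogeneity by $2$. Its basis consists of the trees $X^k\prod_j\mcl I(\tau_j)$ and $\Xi_iX^k\prod_j\mcl I(\tau_j)$ below a fixed homogeneity.

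A model $Z=(\Pi,\Gamma)$ is always admissible for a fixed truncation of the heat kernel, and periodic in space. The period is arbitrary and unrelated to $\Omega$. The norm $\|Z\|$ and distance $\|Z;\bar Z\|$ are taken over $\RR^d\times[-2,T+2]$. We call $Z$ \emph{smooth} if $(z,z')\mapsto(\Pi_z\tau)(z')$ is smooth for each tree $\tau$. The only hypothesis on the noise is that
\begin{equation}\label{A:model}
\xi_i=\Pi_z\Xi_i\text{ for a model $Z$ that is a limit of smooth models.}
\end{equation}

The BPHZ models of a mollified noise are smooth. They converge in probability for the white noises in Corollary \ref{C:noise} and for many other subcritical noises \cite{CH,HS}; see also \cite{H,HP}. The limit then satisfies \eqref{A:model} almost surely. On a bounded set, white noise on $\RR^d$ agrees with a periodic one, so periodicity is no restriction in these examples.

We now state the analytic results that we take from the theory. Fix $\gamma\in(2-\alpha,2)$ and an interval $I$ with $|I|\le1$. Let $\mcl U:=\mcl D^{\gamma,0}$, with values in the function-like sector, and $\mcl V:=\mcl D^{\gamma+\alpha-2,\alpha-2}$ be the spaces of modelled distributions on $\RR^d\times(I^-,I^+]$ with a singularity at $t=I^-$ \cite[Definition 6.2]{H}. Their norms $\|\cdot\|$, and the distances $\|\cdot\,;\cdot\|$ between elements over two models, are taken uniformly in space. They only compare points at parabolic distance at most $\ell_I$. Ordinary functions are identified with their Taylor lifts, and $\mcl R$ is the reconstruction operator.

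\begin{enumerate}
\item[(R1)] For $\sigma\in C_b^\oo(\RR)$, the maps $U\mapsto\sigma(U)\in\mcl U$ and $U\mapsto U\Xi_i\in\mcl V$, and the products $\mcl U\times\mcl U\to\mcl U$ and $\mcl U\times\mcl V\to\mcl V$, are bounded and Lipschitz on bounded sets, jointly in their arguments and the model. The same holds for the norms over any cylinder $B\times(I^-,I^+]$. The constants depend on $\sigma$ only through bounds on finitely many derivatives. See \cite[Propositions 6.12 and 6.13]{H} and \cite[Section 3]{HP}.

\item[(R2)] There is a linear map $\mcl P:\mcl V\to\mcl U$ such that $\mcl PV-\mcl IV$ is polynomial-valued below homogeneity $\gamma$, and $v=\mcl R\mcl PV$ solves $v_t-\Delta v=\mcl RV$ with $v(I^-)=0$. For models in a bounded set,
\begin{align*}
\|\mcl PV\|&\le C\ell_I^\kappa\|V\|,\\
\|\mcl PV;\bar{\mcl P}\bar V\|&\le C\ell_I^\kappa\big(\|V;\bar V\|+\|Z;\bar Z\|(\|V\|+\|\bar V\|)\big).
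\end{align*}
See \cite[Proposition 6.16, Theorem 7.1, and Lemma 7.3]{H}. The last two are phrased for periodic $V$, but periodicity is needed there only to have bounds that are uniform in space.

\item[(R3)] For $U\in\mcl U$, the function $\mcl RU$ is the coefficient of $\mathbf 1$. For a smooth model, $\mcl RV(z)=(\Pi_zV(z))(z)$ when $t>I^-$, and $\mcl RV$ is the unique extension in $C^{\alpha-2}$ of this function that vanishes for $t<I^-$. See \cite[Remark 3.15, Propositions 3.28 and 6.9]{H}.
\end{enumerate}

\section{Preliminary remarks and the definition of solutions}\label{S:prelim}

\subsection{Local-in-time solutions on the whole space}

Given $\phi\in C_b(\RR^d)$ and $f\in C_b(\RR^d\times I)$, let $\Theta$ be the bounded solution of $\Theta_t-\Delta\Theta=f$ with $\Theta(I^-)=\phi$, and consider
\begin{equation}\label{E:fixed}
U=\Theta+\mcl P\Big(\sum_i\sigma_i(U)\Xi_i\Big),\qquad\Phi:=\mcl RU .
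\end{equation}
When $f=0$, the solution operator and its nonlinear part are
\[
S_I\phi:=\Phi(I^+)\qquad\text{and}\qquad N_I(\phi):=S_I\phi-P_I\phi .
\]
A bar indicates the objects associated with a second set of data $(\bar Z,\bar\phi,\bar f)$.

\begin{lemma}\label{L:local}
For each $M$ there are $h,C>0$ with the following property. Assume that $\ell^2=|I|\le h$, $\|Z\|\le M$, and $\|\phi\|_\oo+\ell^2\|f\|_\oo\le M$, and likewise for the barred data. Set
\[
\delta:=\|\phi-\bar\phi\|_\oo+\ell^2\|f-\bar f\|_\oo+\|Z;\bar Z\| .
\]
Then \eqref{E:fixed} has a unique solution with $\|U-\Theta\|\le1$, the function $\Phi$ is continuous on $\RR^d\times I$, and
\begin{equation}\label{E:local}
\|\Phi-\Theta\|_\oo\le C\ell^\kappa,\qquad \|(\Phi-\Theta)-(\bar\Phi-\bar\Theta)\|_\oo\le C\ell^\kappa\delta .
\end{equation}
Moreover, $N_I$ is continuously differentiable, and, for $\psi\in C_b(\RR^d)$,
\begin{equation}\label{E:supdep}
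|N_I'(\phi)\psi|\le C\ell^\kappa\mcl M_\ell\psi,\qquad
|N_I'(\phi)\psi-\bar N_I'(\bar\phi)\psi|\le C\ell^\kappa\delta\,\mcl M_\ell\psi .
\end{equation}
\end{lemma}

\begin{proof}
Heat kernel bounds give $\|\Theta\|\le C(\|\phi\|_\oo+\ell^2\|f\|_\oo)$. By (R1) and (R2), for small $h$ the right-hand side of \eqref{E:fixed} is a contraction of the unit ball around $\Theta$. Comparing two fixed points gives $\|U;\bar U\|\le C\delta$ and \eqref{E:local}. Continuity at $t=I^-$ follows from (R2) on shorter intervals.

To prove \eqref{E:supdep}, we localize (R2). Let $\|\cdot\|_y$ be the norm over $B_{(\sqrt d+2)\ell}(y)\times(I^-,I^+]$, set
\[
\|V\|_{[x]}:=\sup_y\,(1+|x-y|/\ell)^{-\nu}\|V\|_y,
\]
and use the same notation for distances. We claim that both inequalities in (R2) hold for these weighted norms.

Let $(\chi_k)_{k\in\ell\ZZ^d}$ be a smooth partition of unity at scale $\ell$, with $\chi_k$ supported in $\overline{B_{\sqrt d\ell}(k)}$. The $\chi_k$ are bounded in $\mcl U$ uniformly in $\ell$, and hence $\|\mcl P(\chi_kV)\|\le C\ell^\kappa\|V\|_k$. Away from the support of $\chi_k$, the modelled distribution $\mcl P(\chi_kV)$ is polynomial-valued. There, it is the lift of a bounded caloric function that vanishes at $t=I^-$. Compare this function, in half-spaces, with multiples of $\exp((t-I^-)/\ell^2-e\cdot(x-k)/\ell)$, $|e|=1$. After extending it by zero to earlier times, interior derivative estimates give
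\[
\|\mcl P(\chi_kV)\|_y\le C\ell^\kappa e^{-|y-k|/\ell}\|V\|_k .
\]
The same argument applies to the difference of $\mcl P(\chi_kV)$ and $\bar{\mcl P}(\chi_k\bar V)$. Summing over $k$ proves the claim.

The difference quotients of $U$ in the direction $\psi$ solve a linear equation whose coefficients converge to $\sigma_i'(U)$. They therefore converge to the solution of
\[
W=P_{t-I^-}\psi+\mcl P\Big(\sum_i\sigma_i'(U)W\Xi_i\Big).
\]
The first term on the right has weighted norm at most $C\mcl M_\ell\psi(x)$. By the claim, the local form of (R1), and linearity in $W$,
\begin{align*}
\|W-P_{t-I^-}\psi\|_{[x]}&\le C\ell^\kappa\|W\|_{[x]},\\
\|W;\bar W\|_{[x]}&\le C\ell^\kappa\Big(\|W;\bar W\|_{[x]}+\delta\big(\|W\|_{[x]}+\|\bar W\|_{[x]}\big)\Big).
\end{align*}
All of these norms are finite, so \eqref{E:supdep} follows for small $h$. Its second inequality shows that $N_I'$ is continuous.
\end{proof}

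\subsection{Smooth models and the domain of dependence}

For a smooth model, \eqref{E:fixed} is a classical parabolic equation.

\begin{lemma}\label{L:smooth}
If $Z$ is smooth, then there are $F^0,F^1\in C_b^\oo$, independent of $\phi$, $f$, and $I$, such that $\Phi$ is the bounded weak solution of
\begin{equation}\label{E:smooth}
\Phi_t=\Delta\Phi+F(x,t,\Phi,D\Phi)+f,\qquad F(x,t,u,p):=F^0(x,t,u)+F^1(x,t,u)\cdot p .
\end{equation}
\end{lemma}

\begin{proof}
Below homogeneity $\gamma$, we have $U=\Phi\mathbf 1+\Phi'\cdot X+\mcl I(\sum_i\sigma_i(U)\Xi_i)$ for some vector $\Phi'$. By induction, the coefficient of a tree $\tau$ in $\sum_i\sigma_i(U)\Xi_i$ is a polynomial in $\Phi'$ and the derivatives of the $\sigma_i$ at $\Phi$. Its degree in $\Phi'$ is the number $k$ of factors $X_j$ in $\tau$. If $\tau$ contains $n\ge1$ noises, then its homogeneity is $n\alpha-2+k$. Only trees of negative homogeneity contribute to the formula in (R3), and for these $k\le1$. The reconstruction is therefore affine in $\Phi'$.

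Since $\gamma>1$, $D\Phi(z)$ is the spatial gradient of $\Pi_zU(z)$ at $z$. Besides $X$, only the $\mcl I\tau$ of homogeneity less than $1$ contribute to this gradient, and they have $k=0$. Thus $D\Phi-\Phi'$ is a smooth function of $(x,t,\Phi)$, which gives the form of $F$. Finally, $|\Phi'|\le C(t-I^-)^{-1/2}$, so $F(x,t,\Phi,D\Phi)$, extended by zero, belongs to $C^{-1}\subset C^{\alpha-2}$ and equals the reconstruction. Uniqueness is in Lemma \ref{L:classical}(a).
\end{proof}

We refer to \eqref{E:smooth} with $f=0$ as the renormalized equation. For a BPHZ model, $F$ is $\sum_i\sigma_i(u)\xi_{i,\eps}$ plus the usual counterterms \cite{BCCH}. By uniqueness, $S_I=S_{I_2}S_{I_1}$ whenever $I$ is the union of consecutive intervals $I_1$ and $I_2$.

The next lemma takes the place of the domain of dependence property in \cite[Lemma 3.3]{S}. It improves the supremum in \eqref{E:supdep} to an average. This is essential, because a tiny piece of $\del\Omega$ changes the solution by a large amount on a tiny set.

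\begin{lemma}\label{L:dependence}
In the setting of Lemma \ref{L:local}, for smooth models and after decreasing $h$,
\[
|N_I'(\phi)\psi|\le C\ell^\kappa\rho_\ell*|\psi|,\qquad
|N_I'(\phi)\psi-\bar N_I'(\bar\phi)\psi|\le C\ell^\kappa\delta\,\rho_\ell*|\psi| .
\]
\end{lemma}

\begin{proof}
For $k\ge0$, let $\ell_k:=2^{-k}\ell$, $t_k:=I^-+\ell_k^2$, and $I_k:=[t_{k+1},t_k]$, and set
\[
\phi_k:=S_{[I^-,t_k]}\phi,\qquad w_k:=S_{[I^-,t_k]}'(\phi)\psi,\qquad a_k:=N'_{I_k}(\phi_{k+1})w_{k+1}.
\]
The chain rule gives $w_k=P_{I_k}w_{k+1}+a_k$. Since $\|w_k-P_{\ell_k^2}\psi\|_\oo\to0$ by \eqref{E:supdep},
\begin{equation}\label{E:series}
w_j-P_{\ell_j^2}\psi=\sum_{k\ge j}P_{t_j-t_k}a_k .
\end{equation}
Fix $\eta>0$, let $\Psi_k:=\rho_{\ell_k}*(|\psi|+\eta)$, and let $A:=\sup_k\|w_k/\Psi_k\|_\oo$, which is finite. Then \eqref{E:supdep} and \eqref{E:weights} give $|a_k|\le CA\ell_k^\kappa\Psi_k$ and, for $k\ge j$, $P_{t_j-t_k}\Psi_k\le C\Psi_j$. Hence
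\[
|w_j-P_{\ell_j^2}\psi|\le CA\ell_j^\kappa\Psi_j\qquad\text{and}\qquad A\le C+C\ell^\kappa A .
\]
For small $h$ we obtain $A\le C$. Taking $j=0$ and $\eta\to0$ proves the first inequality.

Next, let $A':=\sup_k\|(w_k-\bar w_k)/\Psi_k\|_\oo$. Because $\|\phi_k-\bar\phi_k\|_\oo\le C\delta$, we have $|a_k-\bar a_k|\le C\ell_k^\kappa(\delta+A')\Psi_k$. Now \eqref{E:series} gives $A'\le C\ell^\kappa(\delta+A')$, and the second inequality follows.
\end{proof}

\subsection{The definition of sub- and super-solutions}

A pair $(\Phi,f)$ of bounded continuous functions on $\RR^d\times J$ is a \emph{test pair} for $Z$ if, on every sufficiently short interval $I\subset J$, the function $\Phi$ is given by Lemma \ref{L:local} with data $\Phi(I^-)$ and $f$. Suppose that $Z_n\to Z$ are smooth, that $\Phi_n$ solves \eqref{E:smooth} for $Z_n$ with forcing $f_n$, and that $(\Phi_n,f_n)$ converges uniformly. Then, by \eqref{E:local}, the limit is a test pair.

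\begin{definition}\label{D:sol}
An upper (resp.\ lower) semicontinuous $w:Q\to\RR$ is a sub-solution (resp.\ super-solution) if the following holds. Let $(x_0,t_0)\in Q$, and let $(\Phi,f)$ be a test pair on $\RR^d\times[s,t_0]$ for some $s<t_0$. If $w\le\Phi$ (resp.\ $w\ge\Phi$) near $(x_0,t_0)$ in $\{t\le t_0\}$, with equality at $(x_0,t_0)$, then
\[
f(x_0,t_0)\le0\qquad(\text{resp. }f(x_0,t_0)\ge0).
\]
A solution is a function with both properties.
\end{definition}

The proof of stability uses a small localized perturbation of the test function, in the spirit of the bump construction of \cite[Lemma 4.2]{S}.

\begin{lemma}\label{L:stability}
Let $Z_n\to Z$ be smooth, and let $u_n$ be classical solutions in $Q$ of the corresponding renormalized equations. If $u_n\to u$ locally uniformly, then $u$ is a solution.
\end{lemma}

\begin{proof}
We check the sub-solution property, the other being symmetric. Suppose that $\Phi$ touches $u$ from above at $z_0=(x_0,t_0)$ and $f(z_0)>0$. For small $\ell$, we have $u\le\Phi$ and $f>0$ on $\mcl N:=\overline{B_\ell(x_0)}\times[t_0-\ell^2,t_0]\subset Q$. Choose $\theta\in C_b^\oo$ with $\theta(z_0)=-1$, $\theta=1$ on the parabolic boundary of $\mcl N$, $|\theta|\le1$, and $|\theta_t-\Delta\theta|\le C\ell^{-2}$.

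Let $\Phi_n$ solve \eqref{E:smooth} for $Z_n$, starting from $\Phi+\eta\theta$ at time $t_0-\ell^2$, with forcing $f+\eta(\theta_t-\Delta\theta)$. For small $\eta>0$, this forcing is positive on $\mcl N$. By \eqref{E:local},
\[
\|\Phi_n-\Phi-\eta\theta\|_\oo\le C\ell^\kappa\big(\eta+\|Z_n;Z\|\big)\le\eta/2,
\]
if $\ell$ was chosen small enough and $n$ is large. For large $n$, therefore, $u_n<\Phi_n$ on the parabolic boundary of $\mcl N$. The classical comparison principle gives $u_n(z_0)\le\Phi_n(z_0)\le u(z_0)-\eta/2$, which is impossible as $n\to\oo$.
\end{proof}

\section{An estimate that does not depend on the domain}\label{S:estimate}

In this section the models are smooth, and the boundary condition is replaced by absorption at a rate $q=q(x)\ge0$. For $q,g,\phi\in C_b^\oo$, the problem
\begin{equation}\label{E:pen}
u_t=\Delta u+F(x,t,u,Du)+q(g-u)\quad\text{in }\RR^d\times(0,T],\qquad u(0)=\phi,
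\end{equation}
has a unique solution in $C_b^\oo$. The point is to estimate it independently of $q$, and in terms of $\|Z\|$ rather than $F$.

The first bound is obtained by restarting local solutions from constants, as in \cite[Lemma 3.5]{S}. For $q=0$, global bounds are known from \cite{ES}.

\begin{lemma}\label{L:bound}
There is $M_0$, depending only on $T$, the structure of the equation, and a bound for $\|Z\|$, such that, if $\phi$ and $g$ take values in $[a,b]$ up to time $t$, then $a-M_0\le u\le b+M_0$ up to time $t$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:local} to $\sigma_i(\cdot+k)$ with zero data. This gives $h_0>0$, independent of $k\in\RR$, such that the solution $\Phi$ of the renormalized equation started from the constant $k$ satisfies $|\Phi-k|\le1$ for a time $h_0$. If $u(s)\le k-1$ and $g\le k-1$, then $q(g-\Phi)\le0$, so $u\le\Phi\le k+1$ on $[s,s+h_0]$. Begin with $k=b+1$, and increase $k$ by $2$ at each step. The lower bound is symmetric.
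\end{proof}

Let $P^q_t:=e^{t(\Delta-q)}$, and define
\[
Y_I:=P^q_{|I|}u(I^-)+\int_IP^q_{I^+-t}\big(qg(t)\big)\,dt .
\]
This is the value at time $I^+$ of the solution of \eqref{E:pen} with $F=0$ that starts from $u(I^-)$. The main estimate is the following.

\begin{lemma}\label{L:main}
For each $M$ there are $h,C>0$, independent of $q$, with the following property. If $\|Z\|,\|\phi\|_\oo,\|g\|_\oo\le M$, then
\begin{equation}\label{E:close}
\|u(I^+)-Y_I\|_\oo\le C\ell_I^\kappa\qquad\text{whenever }|I|\le h .
\end{equation}
If $\bar u$ solves \eqref{E:pen} with the same $q$, and with data $(\bar Z,\bar\phi,\bar g)$ satisfying the same bounds, then
\begin{equation}\label{E:lip}
\|u-\bar u\|_\oo\le C\big(\|\phi-\bar\phi\|_\oo+\|g-\bar g\|_\oo+\|Z;\bar Z\|\big).
\end{equation}
\end{lemma}

Errors will be measured by the absorption probability
\[
\pi_t:=1-P^q_t1=\int_0^tP^q_sq\,ds\in[0,1],\qquad \pi_I:=\pi_{|I|}.
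\]
It is nondecreasing in $t$. Since $0\le P^q_t\le P_t$ as kernels,
\begin{equation}\label{E:pi}
P^q_t\pi_s=\pi_{t+s}-\pi_t,\qquad P_t\pi_s\le\pi_{t+s},\qquad |(P_t-P^q_t)\psi|\le\|\psi\|_\oo\pi_t .
\end{equation}
By the first identity, absorption probabilities over consecutive intervals telescope. The next lemma says that their spatial averages almost do.

\begin{lemma}\label{L:count}
Let $s>0$, $n\in\mathbb N$, $\ell:=\sqrt s$, and $L:=\sqrt{ns}$. Then, with $C$ depending only on $d$ and $\kappa$,
\[
\sum_{i=0}^{n-1}P^q_{is}\big(\pi_s+\rho_\ell*\pi_s\big)\le Cn^{\kappa/4}\big(\pi_{ns}+\rho_\ell*\pi_{ns}+\rho_L*\pi_{ns}\big).
\]
\end{lemma}

We first show how this yields the main estimate.

\begin{proof}[Proof of Lemma \ref{L:main}]
Replacing $q$ by $q+c$ and letting $c\to0$ at the end, we may assume that $\inf q>0$. By Lemma \ref{L:bound}, $\|u\|_\oo\le M+M_0$. We take $h$ small enough that Lemmas \ref{L:local} and \ref{L:dependence} apply to data of size $M+M_0+1$. Fix an interval $J_0$ with $|J_0|\le h$. For $I\subset J_0$, define
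\[
r_I:=u(I^+)-Y_I-N_I(u(I^-)),\qquad b_I:=Y_I-P_Iu(I^-),
\]
and
\[
e_I:=u(I^+)-S_Iu(I^-)=b_I+r_I .
\]
By \eqref{E:pi}, $|b_I|\le C\pi_I$.

\smallskip
\emph{Step 1: a series for the remainder.} By Duhamel's formula and the smoothness of $u$, both $u(I^+)-Y_I$ and $N_I(u(I^-))$ equal
\[
|I|\,F\big(\cdot,I^-,u(I^-),Du(I^-)\big)+O(|I|^2).
\]
Thus $\|r_I\|_\oo=O(|I|^2)$. The constant here depends on $q$ and $F$, and is only used qualitatively. Since $\pi_I\ge1-e^{-|I|\inf q}$, it follows that
\[
\beta:=\sup_{I\subset J_0}\left\|\frac{\rho_{\ell_I}*|r_I|}{\rho_{\ell_I}*\pi_I}\right\|_\oo<\oo .
\]

Let $I_1$ and $I_2$ be the left and right halves of $I$. The flow properties of the linear problem and of $S$ read
\begin{align*}
u(I^+)-Y_I&=P^q_{|I_2|}\big(u(I_1^+)-Y_{I_1}\big)+u(I^+)-Y_{I_2},\\
N_I(\psi)&=N_{I_2}(S_{I_1}\psi)+P_{I_2}N_{I_1}(\psi).
\end{align*}
Therefore $r_I=P^q_{|I_2|}r_{I_1}+r_{I_2}+d_I$, where, with $\psi_I:=S_{I_1}u(I^-)$,
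\begin{equation}\label{E:defect}
d_I=\int_0^1N'_{I_2}(\psi_I+\theta e_{I_1})\,e_{I_1}\,d\theta+\big(P^q_{|I_2|}-P_{I_2}\big)N_{I_1}(u(I^-)).
\end{equation}
Let $J\subset J_0$, and let $\mcl D_k$ be its partition into $2^k$ equal intervals. Iterating the last identity, and using $\sum_{I\in\mcl D_k}\|r_I\|_\oo\to0$, we obtain
\begin{equation}\label{E:sew}
r_J=\sum_{k\ge0}\sum_{I\in\mcl D_k}P^q_{J^+-I^+}d_I .
\end{equation}

\emph{Step 2: proof of \eqref{E:close}.} The function $\psi_I+\theta e_{I_1}$ is a convex combination of $\psi_I$ and $u(I_1^+)$, so it is bounded by $M+M_0+1$. Lemma \ref{L:dependence}, \eqref{E:local}, and \eqref{E:pi} give
\[
|d_I|\le C\ell_I^\kappa\big(\rho_{\ell_{I_1}}*|e_{I_1}|+\pi_I\big)\le C(1+\beta)\,\ell_I^\kappa\big(\pi_I+\rho_{\ell_I}*\pi_I\big).
\]
For $I\in\mcl D_k$, we have $\ell_I=\ell_k:=2^{-k/2}\ell_J$. Lemma \ref{L:count} with $n=2^k$, inserted in \eqref{E:sew}, yields
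\begin{equation}\label{E:rbound}
|r_J|\le C(1+\beta)\,\ell_J^\kappa\sum_{k\ge0}2^{-k\kappa/4}\big(\pi_J+\rho_{\ell_k}*\pi_J+\rho_{\ell_J}*\pi_J\big).
\end{equation}
Convolving with $\rho_{\ell_J}$ and using \eqref{E:weights}, we find $\beta\le Ch^{\kappa/2}(1+\beta)$. Hence $\beta\le1$ if $h$ is small. Since $\pi_J\le1$, \eqref{E:rbound} now gives $\|r_J\|_\oo\le C\ell_J^\kappa$. Together with \eqref{E:local}, this proves \eqref{E:close}.

\smallskip
\emph{Step 3: proof of \eqref{E:lip}.} Set
\[
\delta:=\sup_{t\in J_0}\|u(t)-\bar u(t)\|_\oo+\|g-\bar g\|_\oo+\|Z;\bar Z\|,
\]
and define $\beta'<\oo$ in the same way as $\beta$, with $r_I-\bar r_I$ in place of $r_I$. We have $|b_I-\bar b_I|\le C\delta\pi_I$, and the arguments of $N'_{I_2}$ and $\bar N'_{I_2}$ in \eqref{E:defect} differ by at most $C\delta$. The second inequalities in Lemma \ref{L:dependence} and \eqref{E:local}, and the bound $\beta\le1$, give
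\begin{align*}
|d_I-\bar d_I|&\le C\ell_I^\kappa\Big(\delta\,\rho_{\ell_{I_1}}*|e_{I_1}|+\rho_{\ell_{I_1}}*|e_{I_1}-\bar e_{I_1}|+\delta\pi_I\Big)\\
&\le C(\delta+\beta')\,\ell_I^\kappa\big(\pi_I+\rho_{\ell_I}*\pi_I\big).
\end{align*}
Thus \eqref{E:rbound} holds for $r_J-\bar r_J$, with $\delta+\beta'$ in place of $1+\beta$. As before, $\beta'\le\delta$ and $\|r_J-\bar r_J\|_\oo\le C\ell_J^\kappa\delta$.

Take $J=[J_0^-,t]$ with $t\in J_0$. Then $\|Y_J-\bar Y_J\|_\oo\le\|u(J_0^-)-\bar u(J_0^-)\|_\oo+\|g-\bar g\|_\oo$, and so, using \eqref{E:local} once more,
\[
\sup_{t\in J_0}\|u(t)-\bar u(t)\|_\oo\le\|u(J_0^-)-\bar u(J_0^-)\|_\oo+\|g-\bar g\|_\oo+Ch^{\kappa/2}\delta .
\]
Choose $h$ with $Ch^{\kappa/2}\le1/2$, absorb the supremum contained in $\delta$, and iterate over $\lceil T/h\rceil$ intervals.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:count}]
By parabolic scaling, which only changes $q$, we may assume that $s=\ell=1$ and $L=\sqrt n$. The terms $P^q_i\pi_1$ add up to $\pi_n$. To treat the others, let
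\[
a:=n^{\kappa/16}\qquad\text{and}\qquad k:=\lceil a^4\rceil\le2n^{\kappa/4}.
\]
Each term with $i<k$ satisfies $P^q_i(\rho_1*\pi_1)\le\rho_1*P_i\pi_1\le\rho_1*\pi_n$, which is enough. We may therefore assume $k<n$ and consider $i\ge k$. We claim that
\begin{equation}\label{E:kernel}
p_k*\rho_1\le Cp_k+Cn^{-1}\rho_L .
\end{equation}
Granting this, \eqref{E:pi} gives
\begin{align*}
P^q_i(\rho_1*\pi_1)&\le P^q_{i-k}(p_k*\rho_1*\pi_1)\le CP^q_{i-k}\pi_{k+1}+Cn^{-1}\rho_L*P_{i-k}\pi_1\\
&\le C(\pi_{i+1}-\pi_{i-k})+Cn^{-1}\rho_L*\pi_n .
\end{align*}
The sum over $k\le i<n$ is at most $C(k+1)\pi_n+C\rho_L*\pi_n$, as required.

It remains to prove \eqref{E:kernel}. For $b\ge1$, we have $\rho_b(x)\le L^d(b/|x|+b/L)^\nu\rho_L(x)$. The choice of $\nu$ gives $L^da^{-\nu}=n^{-1}$, and therefore
\begin{equation}\label{E:tail}
\rho_b(x)\le Cn^{-1}\rho_L(x)\qquad\text{if }1\le b\le2L/a\text{ and }|x|\ge ab/2 .
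\end{equation}
Note that $a^3\le L$. We split the integral $\int p_k(x-y)\rho_1(y)\,dy$ at $|y|=a$. By \eqref{E:tail} with $b=1$, the part where $|y|>a$ is at most $Cn^{-1}p_k*\rho_L\le Cn^{-1}\rho_L$. If $|y|\le a$ and $|x|\le a^3$, then
\[
p_k(x-y)\le e^{|x||y|/(2k)}p_k(x)\le Cp_k(x).
\]
If $|y|\le a$ and $|x|>a^3$, then $p_k(x-y)\le C\rho_{\sqrt k}(x)$, and \eqref{E:tail} applies with $b=\sqrt k$.
\end{proof}

\section{The Perron construction}\label{S:perron}

From now on, $Z$ satisfies \eqref{A:model}, and $g$ is bounded and uniformly continuous on $\RR^d\times[0,T]$. Let $\mathsf B$ be the Brownian motion with generator $\Delta$, and let $\tau:=\inf\{t>0:\mathsf B_t\notin\Omega\}$. We call $x_0\in\del\Omega$ \emph{regular} if \eqref{E:wiener} holds. We use the following classical facts \cite{AG,PS}.
\begin{itemize}
\item If $x_0$ is regular, then $\PP_x(\tau>t)\to0$ as $x\to x_0$, for each $t>0$.
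\item If $x_0$ is irregular, then $\PP_{x_0}(\tau>0)=1$.
\item The irregular points form a set of zero capacity (Kellogg's theorem).
\end{itemize}

The first two lemmas produce a candidate solution and describe its boundary behavior.

\begin{lemma}\label{L:candidate}
The map that sends smooth $(Z,g)$ to the variational solution of the renormalized equation in $Q$ satisfies
\begin{equation}\label{E:lipQ}
\sup_Q|u-\bar u|\le C\big(\|g-\bar g\|_\oo+\|Z;\bar Z\|\big)
\end{equation}
on bounded sets of data, with $C$ independent of $\Omega$. Its continuous extension $u=u[\Omega,g]$ is a bounded continuous solution. With $u(0):=g(0)$, it satisfies, for $x\in\Omega$ and $0<s\le\min(h,t)$,
\begin{equation}\label{E:mean}
\Big|u(x,t)-\EE_x\big[g(\mathsf B_\tau,t-\tau)1_{\{\tau\le s\}}+u(\mathsf B_s,t-s)1_{\{\tau>s\}}\big]\Big|\le Cs^{\kappa/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{L:boundary}
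The conclusions of Theorem \ref{T:wiener} hold for $u[\Omega,g]$.
\end{lemma}

The other two lemmas identify the candidate with the envelopes. Each has a counterpart, with the same proof, in which sub- and super-solutions are exchanged.

\begin{lemma}\label{L:comparison}
If $w$ is a sub-solution and $w^*\le g$ on $\del_pQ$, then $w\le u[\Omega,g]$.
\end{lemma}

\begin{lemma}\label{L:upper}
For every $\eta>0$, there are super-solutions $v_j$ such that $(v_j)_*\ge g-\eta$ on $\del_pQ$ and $v_j\to u[\Omega,g]$ pointwise in $Q$.
\end{lemma}

The main results follow quickly, so we give their proofs first.

\begin{proof}[Proofs of Theorems \ref{T:perron} and \ref{T:wiener} and Corollary \ref{C:noise}]
Extend $g$ to a bounded uniformly continuous function on $\RR^d\times[0,T]$. Lemma \ref{L:comparison} and its counterpart give $\underline u\le u[\Omega,g]\le\overline u$. Lemma \ref{L:upper}, applied to $g+\eta$, and \eqref{E:lipQ} give
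\[
\overline u\le u[\Omega,g+\eta]\le u[\Omega,g]+C\eta ,
\]
and likewise $\underline u\ge u[\Omega,g]-C\eta$. Hence $\underline u=\overline u=u[\Omega,g]$, and in particular this function does not depend on the extension. This proves Theorem \ref{T:perron}(a) and (c). Part (b) follows from \eqref{E:lipQ} upon extending $g$ and $\bar g-g$ without increasing their norms. Theorem \ref{T:wiener} is now Lemma \ref{L:boundary}, and the corollary follows from part (b) and the convergence of the models.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:candidate}]
Let $Z$ and $g$ be smooth, and let $\Omega'\Subset\Omega$ have smooth boundary. Choose $\chi\in C_b^\oo(\RR^d)$ that vanishes on $\overline{\Omega'}$ and is positive elsewhere. Solve \eqref{E:pen} with $q=\Lambda\chi$ and $\phi=g(0)$. Let $\Lambda\to\oo$, and then let $\Omega'$ increase to $\Omega$. By Lemma \ref{L:classical}, the solutions converge to the variational solution. Lemma \ref{L:bound} and \eqref{E:lip} pass to the limit, which gives \eqref{E:lipQ}.

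By the Feynman--Kac formula, $Y_{[t-s,t]}$ is the expectation in \eqref{E:mean}, with $\tau$ replaced by the time at which $\mathsf B$ is killed at rate $q(\mathsf B)$. As $\Lambda\to\oo$, this time converges to the exit time from $\Omega'$, which in turn increases to $\tau$. The laws of these exit times have no atoms. Hence \eqref{E:mean} follows from \eqref{E:close} by dominated convergence.

Both estimates are preserved by the continuous extension, which is a solution by Lemma \ref{L:stability}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:boundary}]
Taking $s=t$ in \eqref{E:mean} shows that $u(t)\to g(0)$ uniformly in $\Omega$ as $t\to0$.

Let $x_0$ be regular and $t_0>0$. For fixed small $s$, the expectation in \eqref{E:mean} tends to $g(x_0,t_0)$ as $(x,t)\to(x_0,t_0)$, because $\tau\to0$ in probability. Hence $\limsup|u(x,t)-g(x_0,t_0)|\le Cs^{\kappa/2}$, and $s$ is arbitrary.

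Now let $x_0$ be irregular. Set $A:=2M_0+4$, and let $h$ and $C$ be the constants in \eqref{E:mean} for data bounded by $A$. Choose $0<s<\min(h,t_0)$ with
\[
Cs^{\kappa/2}\le1\qquad\text{and}\qquad\PP_{x_0}(\tau\le2s)<1/4 .
\]
For $0<\theta<s$, the Markov property gives $\EE_{x_0}[1_{\{\tau>\theta\}}\PP_{\mathsf B_\theta}(\tau\le s)]<1/4$. Letting $\theta\to0$, we find points $x_n\in\Omega$ with $x_n\to x_0$ and $\PP_{x_n}(\tau\le s)\le1/2$.

Take a smooth $g=g(t)$ with values in $[0,A]$ that vanishes for $t\le t_0-s$ and satisfies $g(t_0)=A$. By Lemma \ref{L:bound}, $u(t_0-s)\le M_0$. Then \eqref{E:mean} yields
\[
u(x_n,t_0)\le1+\frac A2+M_0=g(t_0)-1 ,
\]
so the boundary value is not attained at $(x_0,t_0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:comparison}]
The function $w^*$ is upper semicontinuous on the compact set $\overline Q$, so we can fix a constant $A>\sup w$. Let $\eta>0$, and choose $g'\in C_b^\oo$ with $g+\eta\le g'\le g+2\eta$. Let $\Omega'\Subset\Omega$ be smooth and so large that $w<g'$ on $(\Omega\setminus\Omega')\times(0,T]$, and let $\chi$ be as in the proof of Lemma \ref{L:candidate}.

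For $\Lambda,c>0$ and $\lambda\ge0$, consider \eqref{E:smooth} with initial value $g'(0)+\lambda$ and forcing
\[
f^\lambda:=\Lambda\chi\,(g'+\lambda-\Phi^\lambda)+c\,(A+\lambda-\Phi^\lambda).
\]
This is \eqref{E:pen} with $q=\Lambda\chi+c$, and with $g$ replaced by a convex combination of $g'+\lambda$ and $A+\lambda$. By \eqref{E:lip}, the solutions for smooth models $Z_n\to Z$ converge uniformly. We keep the notation $(\Phi^\lambda,f^\lambda)$ for the limit, which is a test pair for $Z$. The map $\lambda\mapsto\Phi^\lambda$ is nondecreasing by classical comparison, and continuous in the uniform norm by \eqref{E:lip}. By Lemma \ref{L:bound}, $\inf\Phi^\lambda\to\oo$ as $\lambda\to\oo$.

The convergence as $Z_n\to Z$ is uniform in $\Lambda$, $c$, and $\Omega'$, so the limits in Lemma \ref{L:classical} remain valid for $Z$. Thus, as $c\to0$ and then $\Lambda\to\oo$, the function $\Phi^0$ converges to $g'$ uniformly on $\del\Omega\times[0,T]$, and to $u[\Omega',g']$ in $\Omega'\times(0,T]$. In particular, for $\Lambda$ large and then $c$ small,
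\[
\Phi^\lambda\ge\Phi^0>g\ge w^*\qquad\text{on }\del_pQ .
\]

Suppose that $w\le\Phi^0$ fails, and let $\lambda>0$ be the smallest number with $w^*\le\Phi^\lambda$ on $\overline Q$. Equality holds at some point, which must lie in $Q$. At that point,
\[
f^\lambda=\Lambda\chi\,(g'+\lambda-w)+c\,(A+\lambda-w)>0,
\]
since $w<g'$ wherever $\chi>0$. This contradicts Definition \ref{D:sol}.

Hence $w\le\Phi^0$. Letting $c\to0$, $\Lambda\to\oo$, and $\Omega'\uparrow\Omega$, in this order, gives $w\le u[\Omega,g']\le u[\Omega,g]+C\eta$. Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:upper}]
Write $u=u[\Omega,g]$, and let
\[
E:=\{x\in\del\Omega: u_*(x,t)\le g(x,t)-\eta\text{ for some }t\in[0,T]\}.
\]
If $E$ is empty, then $v_j=u$ has the required properties. In general, $E$ is compact and, by Lemma \ref{L:boundary}, consists of irregular points. It therefore has zero capacity, and there are $\chi_j\in C_c^\oo(\RR^d;[0,1])$ that equal $1$ near $E$ and tend to $0$ in $H^1(\RR^d)$. Choose finite unions of closed balls $K_j$, decreasing to $E$, such that
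\[
E\subset\operatorname{int}K_j\qquad\text{and}\qquad K_j\subset\operatorname{int}\{\chi_j=1\}.
\]
The sets $\Omega_j:=\Omega\setminus K_j$ increase to $\Omega$.

Let $G$ be the whole-space solution started from a large constant, that is, the limit along smooth models of the solutions of \eqref{E:pen} with $q=0$. It is a solution by Lemma \ref{L:stability}, and by Lemma \ref{L:bound} we can arrange that $G\ge\|g\|_\oo+1$. Set $g_j:=g+\chi_j(G-g)$ and
\[
v_j:=\begin{cases}u[\Omega_j,g_j]&\text{in }\Omega_j\times(0,T],\\ G&\text{in }(\Omega\cap K_j)\times(0,T].\end{cases}
\]
We claim that
\begin{equation}\label{E:claim}
u\le v_j\le G\qquad\text{and}\qquad v_j\to u\quad\text{pointwise in }Q .
\end{equation}
By \eqref{E:lip} and \eqref{E:lipQ}, replacing $Z$ and $g$ by smooth approximations changes $u$, $G$, and $v_j$ by a small amount, uniformly in $j$. It is therefore enough to prove \eqref{E:claim} for smooth $Z$ and $g$.

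In that case, the bounds $u,v_j\le G$ follow from Lemma \ref{L:classical}(a), since $g\le g_j\le G$. The function $(u-g_j)_+$ belongs to $L^2(0,T;H_0^1(\Omega))$ and vanishes near $K_j$, where $g_j=G$. It follows that $(u-v_j)_+\in L^2(0,T;H^1_0(\Omega_j))$, and Lemma \ref{L:classical}(a) gives $u\le v_j$. Finally, $g_j-g\to0$ in $H^1(\RR^d\times(0,T))$, so the convergence follows from Lemma \ref{L:classical}(c). This proves \eqref{E:claim}.

Every point of $\del\Omega_j\cap\Omega$ lies in a closed ball that is disjoint from $\Omega_j$, and is therefore regular for $\Omega_j$. By Lemma \ref{L:boundary}, $v_j$ is continuous in $Q$. It is a super-solution in $\Omega_j\times(0,T]$. At any other point of $Q$, a test function that touches $v_j$ from below also touches $G$ from below, because $v_j\le G$ with equality at that point. Hence $v_j$ is a super-solution in $Q$.

Near $E\times[0,T]$, we have $v_j=G>g$. On the rest of $\del_pQ$, we have $(v_j)_*\ge u_*\ge g-\eta$.
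\end{proof}

\appendix
\section{Equations with smooth coefficients}

In this appendix, $Z$ is a fixed smooth model, $F$ is as in \eqref{E:smooth}, and constants may depend on $F$. Setting $\mathbf a(x,t,u):=\int_0^uF^1(x,t,r)\,dr$, we can write
\[
F(x,t,u,Du)=\operatorname{div}\big(\mathbf a(x,t,u)\big)+b(x,t,u),
\]
where $\mathbf a$ and $b$ are smooth and globally Lipschitz in $u$. For $g\in C_b^\oo$ and any bounded open $\Omega$, the renormalized equation therefore has a unique \emph{variational solution}, that is, a weak solution with $u-g\in L^2(0,T;H_0^1(\Omega))$ and $u(0)=g(0)$. It is obtained by a contraction argument in the energy space, and it is smooth in $Q$ by interior regularity \cite{LSU}. The following facts are standard.

\begin{lemma}\label{L:classical}
\begin{enumerate}
\item[(a)] Let $w$ and $v$ be weak solutions in $\mcl O\times I$ of the equation in \eqref{E:pen}, with additional bounded forcing terms $f_w\le f_v$, and let $w\le v$ initially. Suppose that $(w-v)_+\in L^2(I;H^1_0(\mcl O))$, or that $\mcl O=\RR^d$ and $w,v$ are bounded and continuous. Then $w\le v$.
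\item[(b)] Let $\Omega$ have smooth boundary, and let $\chi\in C_b^\oo$ vanish on $\overline\Omega$ and be positive elsewhere. As $\Lambda\to\oo$, the solutions of \eqref{E:pen} with $q=\Lambda\chi$ and $\phi=g(0)$ converge to the variational solution locally uniformly in $Q$, and to $g$ locally uniformly in $(\RR^d\setminus\overline\Omega)\times[0,T]$.
\item[(c)] Let $\Omega_j\uparrow\Omega$, and let $g_j\in C_b^\oo$ be uniformly bounded with $g_j-g\to0$ in $H^1(\RR^d\times(0,T))$. Then the variational solutions for $(\Omega_j,g_j)$ converge to that for $(\Omega,g)$ locally uniformly in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), test the equation for $w-v$ with $(w-v)_+$, multiplied by $e^{-|x|}$ if $\mcl O=\RR^d$. The term containing $q$ has a favorable sign, the term containing $\mathbf a$ is absorbed by Young's inequality, and Gronwall's lemma applies.

In (b) and (c), denote the approximating solutions by $u_j$, and put $g_j=g$ in (b). Since $F(x,t,u,0)$ is bounded, (a) shows that the $u_j$ are uniformly bounded. By interior estimates, a subsequence converges locally uniformly in $Q$ to some $u$.

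Test the equation with $u_j-g_j$, extended by zero in (c) and multiplied by $e^{-|x|}$ in (b). This bounds $u_j-g_j$ in $L^2(0,T;H^1_{\mathrm{loc}}(\RR^d))$. In (b), it also bounds $\Lambda\iint\chi(u_j-g)^2e^{-|x|}$, so every weak limit of $u_j-g$ vanishes outside the smooth set $\Omega$. In both cases, $u-g\in L^2(0,T;H_0^1(\Omega))$. The weak formulation with test functions in $C_c^\oo(\Omega\times[0,T))$ passes to the limit. Hence $u$ is the variational solution, and the whole sequence converges.

It remains to prove the last assertion in (b). The function $w=u_j-g$ is uniformly bounded, vanishes initially, and satisfies
\[
\big|w_t-\Delta w-F^1(x,t,u_j)\cdot Dw+\Lambda\chi w\big|\le C .
\]
On a ball $B_r(x_0)$ where $\chi$ is bounded away from zero, the functions $\pm(A|x-x_0|^2+A'/\Lambda)$ are barriers, for suitable $A$ and $A'$ independent of $\Lambda$. Thus $|w(x_0,t)|\le A'/\Lambda$.
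\end{proof}

\end{document}
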